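\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\pr}{\mathbf P}
\newcommand{\e}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathbb I}

\begin{document}

\title[First-passage times for walks with long memory]
{First-passage times over moving boundaries for asymptotically stable walks with long memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S_n$ be the partial sums of a stationary linear process. The innovations are attracted to a stable law of index $\alpha\in(1,2]$, and the coefficients are monotone, regularly varying and not summable, so that $S_{[nt]}/c_n$ converges to a linear fractional stable motion of index $H\in(1/\alpha,1)$. We prove that the probability of staying above a fixed level up to time $n$ is asymptotic to a constant multiple of $c_n/n$. A moving boundary $g_n=o(c_n)$ changes it by a slowly varying factor. For monotone boundaries this factor has a positive finite limit if and only if $\sum|g_n|/(nc_n)<\infty$. We also prove a functional limit theorem for the conditioned walk, and we show that the linear fractional stable motion stays above $-1$ up to time $T$ with probability asymptotic to $CT^{H-1}$.
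\end{abstract}

\maketitle

\section{Introduction and main results}
Let $S_0=0$ and $S_n=X_1+\dots+X_n$, $n\ge1$, be a walk whose increments form a stationary sequence. Given real numbers $\{g_n\}$, put
$$
T_g:=\min\{n\ge1:S_n\le g_n\},
$$
and write $\tau_x$ for $T_g$ when $g_n\equiv-x$. We are interested in the decay of $\pr(T_g>n)$ as $n\to\infty$.

Suppose first that the increments are independent and that $S_n/c_n$ converges to a stable law with positivity parameter $\rho\in(0,1)$. Then $\pr(\tau_0>n)$ is regularly varying with index $\rho-1$. Denisov, Sakhanenko and Wachtel \cite{DSW} proved that, for $g_n=o(c_n)$, the ratio $\pr(T_g>n)/\pr(\tau_0>n)$ is slowly varying and the conditioned walk converges to the stable meander. Under an additional local estimate for the renewal function of ladder heights they showed that the ratio stays away from $0$ and $\infty$ if
\begin{equation}\label{test}
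\sum_{n=1}^\infty\frac{\max_{k\le n}|g_k|}{nc_n}<\infty .
\end{equation}
For the Brownian motion this test is due to Uchiyama \cite{U80}. Independent increments under the Lindeberg condition are treated in \cite{DSW18}. The principle behind \cite{DSW18,DSW} is that the functional limit theorem should dictate the tail of $T_g$. The proofs, however, rest on the Markov property and on harmonic functions.

Much less is known when the increments have long memory; see the survey \cite{AS}. Molchan \cite{M99} showed that the fractional Brownian motion stays above $-1$ up to time $T$ with probability $T^{H-1+o(1)}$. Aurzada and Baumgarten \cite{AB} extended this to logarithmic boundaries, and M\"onch \cite{Mo26} has recently obtained sharp asymptotics for $H<1/2$. For general stationary increments and constant boundaries the closest work is by Aurzada, Guillotin-Plantard and P\`ene \cite{AGP}. By counting records they obtained an upper bound of order $c_n/n$, where $c_n$ is the scaling of the walk. Their lower bound is smaller by the typical size of the largest of $n$ increments. The gap is $\sqrt{\log n}$ for Gaussian walks and $n^{1/\alpha+o(1)}$ for tails of index $\alpha$. As far as we know, even the exponent has not been determined for long-memory linear processes with heavy tails.

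In this paper we solve the moving boundary problem for the following standard model. Let $\xi_j$, $j\in\mathbb Z$, be i.i.d.\ with zero mean, and assume that
\begin{equation}\label{A1}
\frac{\xi_1+\dots+\xi_n}{b_n}\Rightarrow L_1,
\end{equation}
where $L$ is a two-sided stable L\'evy process of index $\alpha\in(1,2]$ and of arbitrary skewness. We take $b_n$ increasing. Assume also that
\begin{equation}\label{A2}
a_0\ge a_1\ge\dots>0\ \text{ is regularly varying with index }d-1,\quad 0<d<1-\tfrac1\alpha .
\end{equation}
This includes the fractionally integrated noise FARIMA$(0,d,0)$. Define
$$
X_k:=\sum_{j\ge0}a_j\xi_{k-j},\qquad A_n:=a_0+\dots+a_n,\qquad c_n:=A_nb_n .
$$
The sequence $c_n$ is regularly varying with index $H:=d+1/\alpha\in(1/\alpha,1)$, and
\begin{equation}\label{IP}
\frac{S_{[nt]}}{c_n}\Rightarrow Z_t:=\int_{\mathbb R}\big((t-s)_+^d-(-s)_+^d\big)\,dL_s
\end{equation}
in $D[0,\infty)$; see \cite{Dav,Ast,KM}. The limit is the \emph{linear fractional stable motion}. It is continuous and $H$-self-similar. Conditions \eqref{A1} and \eqref{A2} are in force throughout, and they imply that $\pr(T_g>n)>0$ for all $g$ and $n$.

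\begin{theorem}\label{T1}
For every $x\in\mathbb R$ there exists $V(x)\in(0,\infty)$ such that
\begin{equation}\label{T1.1}
\pr(\tau_x>n)\sim V(x)\frac{c_n}{n},
\end{equation}
and $\int_{-\infty}^0V(x)\,dx=H\,\e\sup_{t\le1}(-Z_t)$. If $g_n=o(c_n)$ then
$$
U_g(n):=\frac{\pr(T_g>n)}{\pr(\tau_0>n)}
$$
is slowly varying. In particular, the tail of $T_g$ is regularly varying with index $H-1$.
\end{theorem}

The exponent $1-H$ does not depend on the skewness, in contrast to the exponent $1-\rho$ for independent increments. As $d\downarrow0$ it tends to $1-1/\alpha$, which is smaller than $1-\rho$ whenever $L$ has positive jumps. Thus an arbitrarily small memory parameter changes the exponent by a fixed amount.

The next result describes the boundaries that affect only the constant.

\begin{theorem}\label{T2}
\begin{itemize}
\item[(a)] If \eqref{test} holds then $U_g(n)$ converges to a limit in $(0,\infty)$.
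\item[(b)] Let $g_n=o(c_n)$ be monotone and let $\Sigma_n:=\sum_{k\le n}|g_k|/(kc_k)\to\infty$. Then there are $c,C>0$ such that, for all large $n$,
$$
c\Sigma_n\le|\log U_g(n)|\le C\Sigma_n .
$$
Moreover, $U_g(n)\to0$ if $g_n$ increases and $U_g(n)\to\infty$ if $g_n$ decreases.
\end{itemize}
\end{theorem}

Hence \eqref{test} is necessary and sufficient for monotone boundaries $g_n=o(c_n)$. No local assumption on the distribution of the innovations is needed. We next condition the walk on survival. Set $s_n(t):=S_{[nt]}/c_n$, $t\in[0,1]$.

\begin{theorem}\label{T3}
There is a continuous process $Z^+$, whose law depends only on that of $Z$, such that for every $g_n=o(c_n)$ the law of $s_n$ given $\{T_g>n\}$ converges weakly on $D[0,1]$ to the law of $Z^+$. The finite-dimensional distributions of $Z^+$ are the limits, as $\gamma\downarrow0$, of those of $Z$ given $\{\inf_{[\gamma,1]}Z>0\}$.
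\end{theorem}

Our estimates are uniform enough to be passed to the limiting process.

\begin{theorem}\label{T4}
There exists $C\in(0,\infty)$ such that
$$
\pr\Big(\inf_{t\le T}Z_t>-1\Big)\sim CT^{H-1}\quad\text{as }T\to\infty .
$$
\end{theorem}

Along the way we obtain regular variation also for boundaries $g_n\sim xc_n$, for all $x$ below a positive threshold; see Proposition~\ref{P:rv}. The constants $V(x)$ and $C$ are not explicit, and we make no claim for $d\le0$ or for coefficients of varying sign.

Our approach replaces the Markov property by a property of dyadic scales. The innovations with $|j|$ of order $2^i$ influence the walk mainly at times of order $2^i$. We first show that this remains so after conditioning on survival (Lemma~\ref{L:apriori}). We then show that changes of the boundary at distant scales act almost independently on the survival probability (Proposition~\ref{P:cross}). These steps require the unknown exponent to be smaller than
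$$
\theta_*:=\frac{\alpha(1-H)}{1+\alpha(1-H)},
$$
which is the exponent that one large innovation can achieve. The inequality $1-H<\theta_*$ is equivalent to $d>0$. To avoid a circular argument, we show that the exponent depends continuously on the boundary and lower the boundary until the estimates apply. The record identity then determines the exponent.

Several ideas are borrowed. The record identity is the mechanism behind \cite{M99,AGP}. Lemma~\ref{L:flip} is a form of the sprinkling used in percolation theory. The gluing in Proposition~\ref{P:cross} is modelled on separation arguments for non-intersecting Brownian paths \cite{L96}. Lemma~\ref{L:local} combines the freezing method of \cite{FP} with Stone's smoothing \cite{St}.

\section{Some results on linear processes}
Positive constants $c,C$ may change from line to line, and $u\asymp v$ means $cv\le u\le Cv$. Potter's bounds and other basic properties of regular variation \cite{BGT} are used without mention.

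We need three known facts about $W_n:=\xi_1+\dots+\xi_n$ and $W_n^*:=\max_{k\le n}|W_k|$. The first two are
\begin{equation}\label{mom}
\e(W_n^*)^p\le Cb_n^p,\qquad 1\le p<\alpha,
\end{equation}
and, for every $\alpha'<\alpha$ and some $s_0>0$,
\begin{equation}\label{cf}
\big|\e e^{i\lambda\xi_1/b_n}\big|\le\exp\{-c|\lambda|^{\alpha'}/n\},\qquad 1\le|\lambda|\le s_0b_n;
\end{equation}
see \cite{IL}. Since $\alpha>1$, the density of $L_1$ is positive everywhere, and $L$ stays in any uniform neighbourhood of any linear function on $[0,1]$ with positive probability \cite{Si}. By the functional version of \eqref{A1} this gives the third fact: for all $M,\eps>0$,
\begin{equation}\label{tube}
\liminf_{n\to\infty}\inf_{|s|\le M}\pr\Big(\max_{k\le n}\Big|\frac{W_k}{b_n}-\frac{sk}n\Big|\le\eps\Big)>0 .
\end{equation}

Put $\eta_m:=\xi_{1-m}$ and $w_t(m):=a_m+\dots+a_{m+t-1}$. Then
$$
S_t=\sum_{j=1}^tA_{t-j}\xi_j+\sum_{m\ge1}w_t(m)\eta_m .
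$$
All coefficients are non-negative. By the Harris inequality \cite{EPW}, events of the form $\{S_t>y_t\text{ for all }t\in I\}$ are therefore positively correlated. The same holds for $Z$, because weak limits preserve association.

The set $J_l:=\{t\in\mathbb N:2^l\le t<2^{l+1}\}$, $l\ge0$, is called \emph{scale} $l$, and $\I_l$ is its indicator. \emph{Block} $i$ is the vector $\omega_i:=(\xi_j,\eta_j)_{j\in J_i}$. Write
$$
Y_t:=S_t/c_t=\sum_{i\ge0}Y_t^{(i)},
$$
where $Y^{(i)}$ is the contribution of block $i$. Define
$$
R_i:=\frac1{b_{2^i}}\max_{k\in J_i}\Big(\Big|\sum_{j=2^i}^k\xi_j\Big|+\Big|\sum_{j=2^i}^k\eta_j\Big|\Big),
\qquad \phi_i(t):=\frac{b_{2^i}w_t(2^i)}{c_t}.
$$
By \eqref{mom}, $\sup_i\e R_i^p<\infty$ for $p<\alpha$. For $0<\kappa_+<1/\alpha$, $0<\kappa_-<1-H$ and $t\in J_l$, set
$$
\psi_i(t):=2^{-\kappa_+(l-i)}\ \text{ if }l\ge i,\qquad \psi_i(t):=2^{-\kappa_-(i-l)}\ \text{ if }l<i .
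$$

\begin{lemma}\label{L:blocks}
For $t\in J_l$,
\begin{equation}\label{infl}
|Y^{(i)}_t|\le CR_i\phi_i(t),\qquad c2^{-|l-i|}\le\phi_i(t)\le C\psi_i(t).
\end{equation}
For $0\le s<t\le n$,
\begin{equation}\label{modulus}
|S_t-S_s|\le Cc_n\frac{A_{t-s}}{A_n}\sum_iR_i\phi_i(n).
\end{equation}
For every $M>0$,
\begin{equation}\label{high}
\liminf_{i\to\infty}\pr\big(Y^{(i)}_t\ge M\phi_i(t)\text{ for all }t\big)>0,\qquad
\inf_{l\ge0}\pr(Y>M\text{ on }J_l)>0 .
\end{equation}
\end{lemma}
\begin{proof}
Let $N=2^i$. Uniformly in $m\in[N,2N]$, we have $w_t(m)\asymp ta_N$ for $t\le N$ and $w_t(m)\asymp A_t$ for $t\ge N$. This gives the bounds on $\phi_i$. The coefficients $A_{t-j}$ and $w_t(m)$ are monotone in $j$ and $m$, so summation by parts gives the first part of \eqref{infl}.

In $S_t-S_s$ the coefficient of $\xi_j$ is unimodal in $j$, is at most $A_{t-s}$, and vanishes for $j>n$. The coefficient of $\eta_m$ is monotone in $m$ and at most $\min\{A_{t-s},(t-s)a_m\}$. Since $(t-s)/n\le CA_{t-s}/A_n$, summation by parts gives \eqref{modulus}.

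Let $I\subset J_i$ be an interval of length $n\ge N/4$, and suppose that the variables $(\eta_m)_{m\in I}$ satisfy the event in \eqref{tube}. Then, for all $t$,
\begin{equation}\label{drift}
\Big|\sum_{m\in I}w_t(m)\eta_m-s\frac{b_n}n\sum_{m\in I}w_t(m)\Big|\le\eps b_nw_t(N),\qquad
\frac{b_n}n\sum_{m\in I}w_t(m)\asymp b_Nw_t(N).
\end{equation}
Take $I=J_i$, $\eps=1$ and $s$ large, and require the partial sums of the $\xi_j$ in the block to be at most $Cb_N$ in modulus. This proves the first part of \eqref{high}.

With probability at least $1/2$, the blocks other than $l$ contribute at most $C$ in modulus on $J_l$. This gives the second part for large $l$. Finally, every $S_t$ is unbounded above because $\sum_mw_t(m)=\infty$, so the Harris inequality covers the remaining $l$.
\end{proof}

The lemma also explains \eqref{IP}. Blocks with $|i-\log_2n|$ large are negligible, and after summation by parts the other blocks are handled by the functional version of \eqref{A1}.

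\section{Proof of Theorem~\ref{T1}}
\subsection{Preliminary estimates}
A \emph{barrier} is a function $f:\mathbb N\to[-\infty,\infty)$ that equals $-\infty$ for all large $t$. Put
$$
\Omega(f):=\{Y_t>f_t\text{ for all }t\},\qquad\pi(f):=\pr(\Omega(f)),\qquad\pr_f:=\pr(\,\cdot\,|\,\Omega(f)).
$$

\begin{lemma}\label{L:flip}
There are $h_0$, $\eps_0>0$ and $C$ with the following property. For all $l\ge0$ and $h\ge h_0$ there is a variable $\zeta_{l,h}\ge0$, determined by block $l+2h$, such that $\e e^{\zeta_{l,h}}\le C$ and
$$
\pr(\Omega(f)\cap G)\ge\e\big[(1-2^{-h/2}\zeta_{l,h})^+;\ \Omega(f-\eps_04^{-h}\I_l)\cap G\big]
$$
for every barrier $f$ and every event $G$ determined by the other blocks.
\end{lemma}
\begin{proof}
Split $J_{l+2h}$ into $v=2^h$ intervals of length $n=2^{l+h}$. For a given interval, let $W$ be the sum of its variables $\eta_m$ and let $W^*$ be the largest modulus of their partial sums. Call the interval \emph{low} if $W^*\le Mb_n$ and $W\le0$. Call it \emph{high} if $W^*\le Mb_n$ and $W\ge b_n$. For a suitable fixed $M$ and all large $h$, the probabilities $p_0$ and $p_1$ of these events are bounded away from zero.

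If $m,m'$ lie in the same interval then $w_t(m')/w_t(m)\to1$ as $h\to\infty$, uniformly in $t$ and $l$. The contribution of the interval to $S_t$ is therefore $w_t(m)(W+o(1)W^*)$. Hence, for large $h$, replacing any low configuration by any high one increases every $S_t$ by at least $b_nw_t(m)/2$. For $t\in J_l$ this increases $Y_t$ by at least $c\,a_{2^{l+2h}}/a_{2^l}\ge\eps_04^{-h}$.

Let $\Omega'=\Omega(f-\eps_04^{-h}\I_l)$. Conditionally on all innovations outside an interval $I$, we obtain
$$
\pr(\Omega(f),\ I\text{ is high}\,|\,\cdot\,)\ge\frac{p_1}{p_0}\,\pr(\Omega',\ I\text{ is low}\,|\,\cdot\,).
$$
Multiply by the indicator of $G$ and divide by one plus the number of high intervals other than $I$. Then take expectations and sum over $I$. If $N_0$ and $N_1$ are the numbers of low and high intervals, the result is
$$
\pr(\Omega(f)\cap G)\ge\e\Big[\frac{p_1N_0}{p_0(N_1+1)};\ \Omega'\cap G\Big].
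$$
Since $x/y\ge1-|x-1|-|y-1|$ for $x\ge0$ and $y>0$, we may take
$$
\zeta_{l,h}=\sqrt v\Big(\Big|\frac{N_0}{p_0v}-1\Big|+\Big|\frac{N_1+1}{p_1v}-1\Big|\Big).
$$
Its exponential moment is bounded by Hoeffding's inequality.
\end{proof}

Fix $\vartheta\in(1-H,\theta_*)$. Since $\vartheta(\alpha+1/(1-H))<\alpha$, we can choose $\kappa_\pm$ and $p$ so that
$$
q:=\vartheta\Big(\frac1{\kappa_+}+\frac1{\kappa_-}\Big)<p<\alpha .
$$
For $K\ge1$, let $\F(K)$ be the class of barriers $f\le K$ such that
\begin{equation}\label{adm}
\pr\big(Y_t>f_t+1/K\text{ for }2^l\le t<2^{l+\ell}\big)\ge K^{-1}2^{-\vartheta\ell},\qquad l\ge0,\ \ell\ge1 .
\end{equation}
This class is closed under lowering the barrier. By the Harris inequality,
\begin{equation}\label{removal}
\parbox{0.8\textwidth}{replacing $f\in\F(K)$ by $-\infty$ on $\ell$ consecutive scales multiplies $\pi(f)$ by at most $K2^{\vartheta\ell}$.}
\end{equation}
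From now on constants may depend on $\vartheta$ and $K$, but not on $f\in\F(K)$.

\begin{lemma}\label{L:apriori}
For all $f\in\F(K)$, $i,l\ge0$ and $\eps,u>0$,
\begin{gather}
\pi(f-\eps\I_l)\le(1+C\eps^{1/4})\pi(f),\label{holder}\\
\pi(f-u\psi_i)\le C(1+u)^q\pi(f),\label{growth}\\
\pr_f(R_i>u)\le Cu^{q-p},\qquad \e_f|X_1|^{1+p-q}\le C.\label{tails}
\end{gather}
\end{lemma}
\begin{proof}
Fix $n$ and consider only those $f\in\F(K)$ that equal $-\infty$ on $[2^n,\infty)$. Let $D\ge2$ be the smallest constant for which \eqref{growth} holds for all such $f$ and all $i,u$. It is finite by \eqref{adm}. We shall bound $D$ independently of $n$.

Replace block $i$ by an independent copy. For a suitable $M$, the copy satisfies $R_i'\le M$ with probability at least $1/2$. By \eqref{infl},
\begin{equation}\label{density}
\pr(\Omega(f)\,|\,\omega_i)\le2\pi\big(f-C(R_i+M)\psi_i\big)\le CD(1+R_i)^q\pi(f).
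\end{equation}
H\"older's inequality now gives $\e_f\exp\{(1-q/p)\zeta_{l,h}\}\le CD$. By Jensen's inequality, $\e_f\zeta_{l,h}\le C\log D$. We apply this bound to the lowered barrier in Lemma~\ref{L:flip} and get
$$
\pi(f)\ge(1-C2^{-h/2}\log D)\,\pi(f-\eps_04^{-h}\I_l).
$$
Consequently, with $\eps_*:=c(\log D)^{-4}$ and $c$ small,
\begin{equation}\label{preholder}
\pi(f-\eps\I_l)\le\big(1+C(\eps/\eps_*)^{1/4}\big)\pi(f),\qquad\eps\le\eps_* .
\end{equation}

The scales on which $u\psi_i>\eps_*$ are consecutive, and their number is at most $1+(1/\kappa_++1/\kappa_-)\log_2^+(u/\eps_*)$. We use \eqref{removal} for these scales and apply \eqref{preholder} successively to the others, where $u\psi_i/\eps_*$ decreases geometrically. This gives
$$
\pi(f-u\psi_i)\le C(1+u/\eps_*)^q\pi(f).
$$
Hence $D\le C(\log D)^{4q}$, and so $D\le C$. This proves \eqref{growth}. The bound \eqref{holder} follows from \eqref{preholder} and, for $\eps>\eps_*$, from \eqref{removal}. The first part of \eqref{tails} follows from \eqref{density}.

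There are only $i$ scales below scale $i$. Since $\vartheta>\kappa_-$, the factor $(1+u)^q$ in \eqref{growth} can therefore be replaced by
$$
(1+u)^{\vartheta/\kappa_+}\min\{2^i,(1+u)^{1/\kappa_-}\}^{\vartheta}\le2^{\kappa_-i}(1+u)^{q-1}.
$$
As in \eqref{density}, this yields $\e_fR_i^{1+p-q}\le C2^{\kappa_-i}$. Since $|X_1|\le C\sum_i2^{-\kappa_-i}R_i$, Minkowski's inequality completes the proof.
\end{proof}

Put $\delta:=\min\{\kappa_+,\kappa_-\}/3$. By \eqref{tails}, for all $j$ and $M$,
\begin{equation}\label{tempered}
\pr_f\big(R_i>M2^{\delta|i-j|}\text{ for some }i\big)\le CM^{q-p}.
\end{equation}
If $0\le e_l\le1/(2K)$ then $f+\sum_le_l\I_l\in\F(2K)$, and \eqref{holder} gives
\begin{equation}\label{margin}
\pr_f\big(Y_t\le f_t+e_l\text{ for some }l\text{ and }t\in J_l\big)\le C\sum_le_l^{1/4}.
\end{equation}

\subsection{Independence of distant scales}
\begin{proposition}\label{P:cross}
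For all $K$ and $\eps>0$ there exists $m$ with the following property. Let $k\ge0$ and $f^{uv}\in\F(K)$, $u,v\in\{0,1\}$. Assume that $f^{uv}_t$ does not depend on $u$ for $t\ge2^k$ and does not depend on $v$ for $t<2^{k+m}$. Then
$$
\Big|\log\frac{\pi(f^{00})\,\pi(f^{11})}{\pi(f^{01})\,\pi(f^{10})}\Big|\le\eps .
$$
\end{proposition}
\begin{proof}
Choose $\lambda_u,\mu_v>0$ so that all row and column sums of the matrix $\lambda_u\mu_v\pi(f^{uv})$ equal $1/2$. On triples $(u,\omega,v)$ consider the product measure $\mathbf Q=\lambda\otimes\pr\otimes\mu$. Let $\nu$ be its restriction to $\Omega:=\{\omega\in\Omega(f^{uv})\}$. Then $\nu$ is a probability measure and a mixture of the laws $\pr_{f^{uv}}$, so it satisfies \eqref{tempered} and \eqref{margin} with $f=f^{uv}$.

Write $\nu(u=1\,|\,v=1)=1/2+\chi$. The ratio in the statement equals $(1+2\chi)^2/(1-2\chi)^2$. It thus suffices to show that, for a given $\beta>0$, the inequality $|\chi|\ge2\beta$ is impossible when $m$ is large.

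\emph{Step 1.} We show that there are $j_0$ and $c_0>0$, depending only on $K$ and $\beta$, such that the following holds for $k+j_0\le j<k+m$. If $E\in\sigma(u,\omega_i:i<j)$ and $F\in\sigma(v,\omega_i:i>j)$, then
\begin{equation}\label{glue}
\nu(E)\ge\beta,\quad\nu(F)\ge\beta\quad\Longrightarrow\quad\nu(E\cap F)\ge c_0 .
\end{equation}
Let $\mathcal R\subset\Omega$ be the event that $R_i\le M2^{\delta|i-j|}$ for all $i$ and that $Y>f^{uv}+2^{-\delta|l-j|}$ on $J_l$ whenever $|l-j|>\ell$. For large $M$ and $\ell$ we have $\nu(\mathcal R)\ge1-\beta/2$. Let $G$ be the set of values of block $j$ for which $Y^{(j)}\ge M'\phi_j$ everywhere.

Take $(u,\omega,v)$ and $(u',\omega',v')$ in $\mathcal R$, take $z\in G$, and form the triple
$$
\big(u,\ ((\omega_i)_{i<j},\,z,\,(\omega'_i)_{i>j}),\ v'\big).
$$
We check that it belongs to $\Omega$. On a scale $l<j-\ell$ its barrier is $f^{uv}$, and by \eqref{infl} its path is at least $Y(\omega)-CM2^{-3\delta(j-l)}$. If $\ell$ is large compared with $M$, this loss is smaller than the margin $2^{-\delta(j-l)}$. Scales $l>j+\ell$ are treated in the same way, by comparison with $Y(\omega')$ and $f^{u'v'}$. On the remaining scales the path is at least $cM'2^{-\ell}-CM2^{\delta\ell}$, which exceeds $K$ for large $M'$. We fix $M$, $\ell$ and $M'$ in this order. By \eqref{high}, $\pr(G)\ge c$ for $j\ge j_0$.

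Now take two triples and two additional copies of block $j$. Exchange $((\omega_i)_{i>j},v)$ between the triples, and exchange their $j$-th blocks with the two copies. This map preserves the product measure. It sends $(E\cap\mathcal R)\times(F\cap\mathcal R)\times G\times G$ into the set where the first triple is in $E\cap F\cap\Omega$ and the second is in $\Omega$. Therefore $\nu(E\cap F)\ge(\beta/2)^2\pr(G)^2$, and \eqref{glue} follows.

\emph{Step 2.} For $r\ge1$ and $k\le s<k+m$, put
$$
F_s:=\nu\big(u=1\,\big|\,v,(\omega_i)_{i\ge s-r}\big).
$$
We show that there is a function $h_s\in[0,1]$ of the blocks with $|i-s|\le r$ such that
\begin{equation}\label{markov}
\nu|F_s-h_s|\le\eps_r,
\end{equation}
where $\eps_r\to0$ as $r\to\infty$ and $\eps_r$ depends only on $r$ and $K$.

Let $e_l=C2^{-2\delta r}2^{-3\delta|l-s|}$ with $C$ large. Define
\begin{align*}
\Omega^-&:=\Big\{R_i\le2^{\delta(s-i)}\text{ for }i<s-r;\ \ \sum_{i\le s+r}Y^{(i)}>f^{uv}+e_l\text{ on }J_l\text{ for }l\le s\Big\},\\
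\Omega^+&:=\Big\{R_i\le2^{\delta(i-s)}\text{ for }i>s+r;\ \ \sum_{i\ge s-r}Y^{(i)}>f^{uv}+e_l\text{ on }J_l\text{ for }l>s\Big\}.
\end{align*}
Under the stated bounds on $R_i$, the omitted blocks contribute at most $e_l$ in modulus on $J_l$. Hence $\widetilde\Omega:=\Omega^-\cap\Omega^+\subset\Omega$. By \eqref{tails} and by \eqref{margin} with $2e_l$, we have $\nu(\widetilde\Omega^c)\le\eps_r$.

The event $\Omega^-$ depends only on $u$ and $(\omega_i)_{i\le s+r}$. The event $\Omega^+$ depends only on $v$ and $(\omega_i)_{i\ge s-r}$. Since $\mathbf Q$ is a product measure, the analogue of $F_s$ for $\nu(\,\cdot\,|\,\widetilde\Omega)$ is a function $h_s$ of the blocks with $|i-s|\le r$. It differs from $F_s$ by at most the conditional probability of $\widetilde\Omega^c$, which gives \eqref{markov}.

\emph{Step 3.} Suppose that $|\chi|\ge2\beta$. Then $\nu F_s=1/2$ and $\nu|F_s-1/2|\ge2\beta$, so that $\nu(F_s-1/2)^\pm\ge\beta$. Fix $r$ with $\eps_r\le c_0\beta/8$. By \eqref{markov}, each of the events $\{h_s>1/2+\beta/4\}$ and $\{h_s<1/2-\beta/4\}$ has $\nu$-probability at least $\beta$.

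Let $s_n=k+j_0+n(2r+2)$ for those $n\ge0$ with $s_n<k+m$. The blocks on which $h_{s_n}$ and $h_{s_{n+1}}$ depend are separated by block $s_n+r+1$. Thus \eqref{glue} gives $\nu|h_{s_n}-h_{s_{n+1}}|\ge c_0\beta/2$, and so
$$
\nu|F_{s_n}-F_{s_{n+1}}|\ge c_0\beta/4 .
$$
But $F_{s_n}$ is a reverse martingale with values in $[0,1]$, whence $\sum_n\nu|F_{s_n}-F_{s_{n+1}}|^2\le1$. This is a contradiction when $m$ is large.
\end{proof}

\subsection{The exponent}
Put $Q_x(T):=\pr(Z_t>xt^H\text{ for }1\le t\le T)$. This is positive by \eqref{IP}, \eqref{high} and the Harris inequality. Association and self-similarity give $Q_x(TT')\ge Q_x(T)Q_x(T')$. Therefore the limit
$$
\theta(x):=-\lim_{T\to\infty}\frac{\log Q_x(T)}{\log T}\le-\log_2Q_x(2)
$$
exists. It is finite and non-decreasing in $x$, and $\theta(x)\to0$ as $x\to-\infty$.

\begin{lemma}\label{L:cont}
The function $\theta$ is continuous.
\end{lemma}
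\begin{proof}
Fix $x_0$ and let $x\le x_0$. Let $f$ equal $x$ on the scales $k\le l<k+\ell$ and $-\infty$ elsewhere. Put $\eps=\eps_04^{-h}$, and call a scale $l$ \emph{bad} if $\zeta_{l,h}>2^{h/4}$. These events are independent, and each has probability at most $\beta_h=C\exp(-2^{h/4})$.

Let $B$ be a subset of our $\ell$ scales. Apply Lemma~\ref{L:flip} successively to the scales outside $B$. Apply the Harris inequality and \eqref{high} to the scales in $B$. This gives
$$
\pr\big(\Omega(f-\eps),\ \text{all bad scales are in }B\big)\le(1-2^{-h/4})^{-\ell}C^{|B|}\pi(f),
$$
where $C$ depends on $x_0$ but not on $h$. Summing over $|B|\le\gamma\ell$, we get
$$
\pi(f-\eps)\le(1-2^{-h/4})^{-\ell}C^{\gamma\ell}\sum_{j\le\gamma\ell}\binom\ell j\pi(f)+(2\beta_h^\gamma)^\ell .
$$
Given $\lambda>0$, choose $\gamma$ small and then $h$ large, so that the right-hand side is at most $2^{\lambda\ell}\pi(f)+2^{-(\theta(x_0)+1)\ell}$. Letting $k\to\infty$ and using \eqref{IP}, we obtain
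$$
Q_{x-\eps}(2^\ell)\le2^{\lambda\ell}Q_{x-\eps/2}(2^\ell)+2^{-(\theta(x_0)+1)\ell}.
$$
Hence $\theta(x-\eps/2)\le\theta(x-\eps)+\lambda$ for all $x\le x_0$.
\end{proof}

\begin{lemma}\label{L:adm}
Let $\theta(x)<\vartheta$ and $\limsup g_t/c_t\le x$. Then there is $K$ such that every barrier with $f_t\le g_t/c_t$ for all $t$ belongs to $\F(K)$. The same is true if, on at most $M$ scales, we require only $f\le M$. In that case $K$ depends on $M$, but not on the position of these scales.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:cont} there are $\eps>0$ and $\ell_0$ with $Q_{x+2\eps}(2^{\ell_0})>2^{-\vartheta\ell_0}$. By \eqref{IP}, for all large $l$,
$$
\pr\big(Y_t>g_t/c_t+\eps\text{ for }2^l\le t<2^{l+\ell_0}\big)\ge2^{-\vartheta\ell_0}.
$$
We multiply these bounds by means of the Harris inequality, and we use \eqref{high} for the small and the exceptional scales. This gives \eqref{adm}.
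\end{proof}

\begin{proposition}\label{P:rv}
If $g_n/c_n\to x$ and $\theta(x)<\theta_*$, then $\pr(T_g>n)$ is regularly varying with index $-\theta(x)$.
\end{proposition}
\begin{proof}
Take $\vartheta>\theta(x)$, and let $0<\gamma<1\le\lambda$. The interval $[\gamma n,\lambda n]$ meets a bounded number of scales. Apply \eqref{holder} to the constant barriers $x\pm\eps$ on this interval and let $n\to\infty$. It follows that $\inf_{\gamma\le t\le\lambda}Z_t/t^H$ has no atom at $x$. Therefore
\begin{equation}\label{window}
\pr(S_t>g_t\text{ for }\gamma n\le t\le\lambda n)\to Q_x(\lambda/\gamma).
\end{equation}
Apply Proposition~\ref{P:cross} with the following four barriers. The constraints at times in $[\gamma n,n]$ are always imposed, those at $t<\gamma n$ are imposed if $u=1$, and those at $n<t\le\lambda n$ are imposed if $v=1$. Together with \eqref{window}, this gives
$$
\lim_{\gamma\downarrow0}\limsup_{n\to\infty}\Big|\log\frac{\pr(T_g>\lambda n)}{\pr(T_g>n)}-\log\frac{Q_x(\lambda/\gamma)}{Q_x(1/\gamma)}\Big|=0 .
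$$
Hence, for every $\lambda\ge1$, the two ratios have a common positive limit. So $\pr(T_g>n)$ and $Q_x$ are regularly varying with the same index, which must be $-\theta(x)$.
\end{proof}

We now use the stationarity of the increments. Put $m_n:=\min_{0\le t\le n}S_t$ and
$$
u_n:=\e\Big(\min_{1\le t\le n}S_t\Big)^+=\e\min_{1\le t\le n}S_t-\e m_n=\e m_{n-1}-\e m_n .
$$
The sequence $u_n$ is non-increasing. By \eqref{modulus}, $m_n/c_n$ is uniformly integrable. Therefore $u_1+\dots+u_n=-\e m_n\sim\mathfrak mc_n$, where $\mathfrak m:=\e\sup_{t\le1}(-Z_t)\in(0,\infty)$. The monotone density theorem gives
\begin{equation}\label{record}
u_n=\int_0^\infty\pr(\tau_{-y}>n)\,dy\sim H\mathfrak m\frac{c_n}n .
\end{equation}

\begin{lemma}\label{L:exp}
We have $\theta(0)\le1-H$.
\end{lemma}
\begin{proof}
Suppose not. By Lemma~\ref{L:cont} there is $x<0$ with $1-H<\theta(x)<\theta_*$. Take $g_n=xc_n$ and $\vartheta>\theta(x)$. By Lemma~\ref{L:adm}, \eqref{tails} and Proposition~\ref{P:rv},
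$$
u_n\le\e[|X_1|;T_g>n]\le C\pr(T_g>n)=n^{-\theta(x)+o(1)}.
$$
This contradicts \eqref{record}.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}\label{S:proof}
By Lemma~\ref{L:exp}, we may apply Lemma~\ref{L:adm} and Proposition~\ref{P:rv} with $x=0$. Thus, for every $g_n=o(c_n)$, the tail of $T_g$ is regularly varying with index $-\theta(0)$. In particular, $U_g$ is slowly varying.

Put $\epsilon_l:=\max_{t\in J_l}|g_t|/c_t$, and let $g^{(k)}$ equal $g$ for $t<2^k$ and $0$ afterwards. Compare both $g$ and $g^{(k)}$ with their maximum, one scale at a time. By \eqref{holder},
\begin{equation}\label{trunc}
\sup_n\big|\log U_g(n)-\log U_{g^{(k)}}(n)\big|\le C\sum_{l\ge k}\epsilon_l^{1/4}.
\end{equation}
Next apply Proposition~\ref{P:cross}, where $u$ selects one of the boundaries $0$, $g^{(k)}$ and $v$ selects one of two horizons $n,n'\ge2^{k+m}$. It shows that $\log U_{g^{(k)}}(n)$ is a Cauchy sequence for every $k$. Consequently, $U_g(n)$ has a limit in $(0,\infty)$ whenever $\sum_l\epsilon_l^{1/4}<\infty$.

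In particular, $\pr(\tau_x>n)/\pr(\tau_0>n)\to V_0(x)\in(0,\infty)$ for every $x$. For $y>0$, by \eqref{tails},
$$
\frac{\pr(\tau_{-y}>n)}{\pr(\tau_0>n)}\le\pr(X_1>y\,|\,\tau_0>n)\le\min\{1,Cy^{-1-p+q}\}.
$$
Dominated convergence and \eqref{record} now give
$$
\pr(\tau_0>n)\int_0^\infty V_0(-y)\,dy\sim H\mathfrak m\frac{c_n}n .
$$
This proves \eqref{T1.1} and the formula for the integral of $V$. It also shows that $\theta(0)=1-H$. \qed

\section{Proof of Theorem~\ref{T2}}
\subsection{Technical preparations}
We have to replace $\eps^{1/4}$ in \eqref{holder} by $\eps$ and to find a matching lower bound. Both will follow from a local estimate for a minimum of linear forms.

Let $N=2^i$, and let $m_i$ minimise $a_m+2ma_N/N$ over $m\ge N$. Then $m_i<3N/2$, and $a_{m_i}-a_{m_i+k}\le2ka_N/N$ for all $k\ge0$. The difference $w_t(m_i)-w_t(m_i+k)$ is symmetric in $t$ and $k$. It is a sum of $\min\{t,k\}$ terms, each at most $a_{m_i}-a_{m_i+t+k}$. Hence it does not exceed $\min\{4tka_N/N,\,ka_N\}$. Since $w_t(m_i)\ge c\min\{t,N\}a_N$, we obtain
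\begin{equation}\label{lip}
0\le1-\frac{w_t(m_i+k)}{w_t(m_i)}\le C\frac kN\qquad\text{for all }t\ge1,\ k\ge0 .
\end{equation}
For $n\le N/2$ put $I_n:=[m_i,m_i+n)\subset J_i$. Given real numbers $y_t$, indexed by a non-empty finite set of times, define
$$
\mu_n:=\min_t\frac{y_t+\sum_{m\in I_n}w_t(m)\eta_m}{w_t(m_i)},\qquad\Delta:=\frac{\mu_n-\mu_0}{b_n}.
$$

\begin{lemma}\label{L:local}
The following bounds hold uniformly in $\{y_t\}$.
\begin{itemize}
\item[(i)] $\pr(x\le\Delta\le x+\eps)\le C(\eps+1/b_n)$ for all $x$, $\eps>0$ and $1\le n\le N/2$.
\item[(ii)] There is $r\in(0,1/4)$ such that, for $n=[rN]$ and all large $N$,
$$
\pr(x<\Delta\le x+\eps)\ge c\eps,\qquad|x|\le1,\quad C/b_n\le\eps\le1 .
$$
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{lip}, summation by parts and \eqref{mom},
\begin{equation}\label{freeze}
\e\Big|\mu_n-\mu_0-\sum_{m\in I_n}\eta_m\Big|\le C\frac nNb_n .
\end{equation}
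Let $n'\le n$. Condition on the $\eta_m$ with $m\in I_n\setminus I_{n'}$, absorb them into $y_t$, and apply \eqref{freeze} with $n'$ in place of $n$. Using \eqref{cf}, we get, for $1\le|\lambda|\le s_0b_n$,
$$
|\e e^{i\lambda\Delta}|\le\exp\Big\{-c\frac{n'}n|\lambda|^{\alpha'}\Big\}+C|\lambda|\frac{n'}n\frac{b_{n'}}{b_n}.
$$
Since $\alpha>1$, we can choose $\beta<\alpha'<\alpha$ with $\beta(1+1/\alpha)>2$. Take $n'=\lceil n|\lambda|^{-\beta}\rceil$. Then $n'\le Cn|\lambda|^{-\beta}$, because $b_n^\beta\le Cn$. It follows that, for some $\gamma>0$,
\begin{equation}\label{integrable}
|\e e^{i\lambda\Delta}|\le C(1+|\lambda|)^{-1-\gamma},\qquad|\lambda|\le s_0b_n .
\end{equation}
Esseen's inequality $\sup_x\pr(x\le\Delta\le x+\eps)\le C\eps\int_{|\lambda|\le1/\eps}|\e e^{i\lambda\Delta}|\,d\lambda$ now gives (i).

Let $n=[rN]$. By \eqref{A1}, \eqref{freeze} and \eqref{integrable},
$$
\sigma:=\sup_{\{y_t\}}\int_{|\lambda|\le s_0b_n}|\e e^{i\lambda\Delta}-\e e^{i\lambda L_1}|\,d\lambda
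$$
is arbitrarily small if $r$ is small and $N$ is large. Put $\chi(z)=(1-z^2/M^2)(\sin z/z)^4$, with $M$ so large that $\int\chi>0$. This function is dominated by the indicator of $(-M,M)$, and its Fourier transform vanishes outside $[-4,4]$. For $\eps\ge4/(s_0b_n)$, Fourier inversion gives
$$
\pr(|\Delta-x|<M\eps)\ge\e\chi\Big(\frac{\Delta-x}\eps\Big)\ge\e\chi\Big(\frac{L_1-x}\eps\Big)-C\sigma\eps .
$$
The density of $L_1$ is bounded, continuous and positive. Hence the last expectation is at least $c\eps$ for $|x|\le2$ and all small $\eps$. This proves (ii) for small $\eps$, and the remaining values follow by monotonicity.
\end{proof}

\begin{lemma}\label{L:upper}
For $f\in\F(K)$, $l\ge0$ and $\eps>0$,
$$
\pi(f-\eps\I_l)\le\exp\{C\eps+C2^{-l/3}\}\,\pi(f).
$$
\end{lemma}
\begin{proof}
In view of \eqref{removal}, we may assume that $l\ge1$ and $\eps\le1$. Let $B=\Omega(f-\eps\I_l)\setminus\Omega(f)$ and $i\in\{l,l+1\}$. Take $n=2^{i-1}$, and let $y_t$ be $S_t-c_tf_t$ with the contribution of $I_n$ removed. On $B$ we have $-C\eps b_n\le\mu_n\le0$. By Lemma~\ref{L:local}(i),
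\begin{equation}\label{band}
\pr\big(B\,\big|\,(\omega_j)_{j\ne i}\big)\le C(\eps+2^{-l/3}),\qquad i=l,\,l+1 .
\end{equation}

For a large constant $C$, define
$$
E(u):=\{Y-Y^{(l)}-Y^{(l+1)}>f-C(1+u)\psi_l\text{ everywhere}\}.
$$
This event is independent of blocks $l$ and $l+1$. Restoring these blocks as in \eqref{density} and using \eqref{growth}, we get $\pr(E(u))\le C(1+u)^q\pi(f)$.

By \eqref{infl}, $B\subset E(R_l)\cup E(R_{l+1})$. The event $E(R_l)$ does not depend on block $l+1$, so \eqref{band} gives
$$
\pr(B\cap E(R_l))\le C(\eps+2^{-l/3})\,\e(1+R_l)^q\,\pi(f).
$$
The event $E(R_{l+1})$ is treated symmetrically.
\end{proof}

\begin{lemma}\label{L:lower}
For every $K$ there are $\ell$ and $\gamma>0$ such that, if $f\in\F(K)$, $f_{2^i}\ge0$ and $0\le\eps\le1$, then
$$
\pi\Big(f-\eps\sum_{|l-i|\le\ell}\I_l\Big)\ge\exp\{c\eps-C2^{-\gamma i}\}\,\pi(f).
$$
\end{lemma}
\begin{proof}
Let $N=2^i$. We may assume that $i$ is large and that $\eps\ge C/b_N$, since otherwise the claim is trivial. We first show that
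\begin{equation}\label{global}
\pi(f-\eps\phi_i)\ge(1+c\eps)\pi(f).
\end{equation}
Take $n=[rN]$ as in Lemma~\ref{L:local}(ii), and put
$$
\mu:=\min_t\frac{S_t-c_tf_t}{b_Nw_t(m_i)}.
$$
Let $\mu'$ be the same minimum with the $\eta_m$, $m\in I_n$, replaced by zero. Let $\mu''$ be obtained from $\mu'$ by replacing by zero also the $\eta_m$ with $m\in I:=[m_i+n,2N)$.

On $\Omega(f)$ we have $0<\mu\le CY_N$ and $|\mu-\mu''|\le CR_i$. By \eqref{tempered} and \eqref{infl}, there is $M$ such that
$$
\pr(|\mu''|\le M)\ge\pi(f)/2 .
$$
Condition on all innovations outside $I_n\cup I$, and suppose that $|\mu''|\le M$. Restore the variables indexed by $I$, whose number is at least $N/4$. On the event \eqref{tube} with slope $s$ and width $\eps'$, the bound \eqref{drift} shows that $\mu'=\Phi(s)+O(\eps')$. Here $\Phi(0)=\mu''$, and the difference quotients of $\Phi$ lie in $[c,C]$. Choose $s$ with $\Phi(s)=0$; then $|s|\le CM$. Since $b_n/b_N\ge c$, \eqref{tube} gives
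$$
\pr\Big(|\mu'|\le\frac{b_n}{2b_N}\Big)\ge c\,\pi(f).
$$
Finally, $\mu=\mu'+\Delta b_n/b_N$. Lemma~\ref{L:local}(ii), applied conditionally on the innovations outside $I_n$, gives $\pr(-\eps<\mu\le0)\ge c\eps\pi(f)$ for $\eps\le b_n/(2b_N)$. By monotonicity this extends to $\eps\le1$. The event $\{-\eps<\mu\le0\}$ is contained in $\Omega(f-\eps\phi_i)\setminus\Omega(f)$, so \eqref{global} follows.

It remains to remove the tails of $\phi_i\le C\psi_i$. On the scales with $|l-i|>\ell$, we use \eqref{holder} if $l<i/2$ and Lemma~\ref{L:upper} if $l\ge i/2$. This gives, for some $\gamma>0$,
$$
\pi(f-\eps\phi_i)\le\exp\{C\eps2^{-\delta\ell}+C2^{-\gamma i}\}\,\pi\Big(f-C\eps\sum_{|l-i|\le\ell}\I_l\Big),
$$
with $C$ independent of $\ell$. Choose $\ell$ large, combine this with \eqref{global}, and replace $\eps$ by $\eps/C$.
\end{proof}

\subsection{Proof of Theorem~\ref{T2}(a)}
Condition \eqref{test} implies that $\sum_l\epsilon_l<\infty$, and in particular that $g_n=o(c_n)$. By Lemma~\ref{L:upper}, the right-hand side of \eqref{trunc} may be replaced by
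$$
C\sum_{l\ge k}(\epsilon_l+2^{-l/3}),
$$
which tends to zero as $k\to\infty$. We saw in Section~\ref{S:proof} that $\log U_{g^{(k)}}(n)$ converges for every $k$. Hence $\log U_g(n)$ converges as well. \qed

\subsection{Proof of Theorem~\ref{T2}(b)}
Since $\Sigma_n\to\infty$, the boundary is unbounded. By \eqref{removal}, replacing finitely many of its values by zero changes $\log U_g$ by $O(1)$. We may therefore assume that $g$ has constant sign, that $|g_t|$ is non-decreasing, and that $|g_t|\le c_t$. Lemma~\ref{L:upper} gives
$$
|\log U_g(n)|\le C+C\sum_{2^l\le n}\epsilon_l\le C+C\Sigma_n .
$$

For the lower bound, take $K$ from Lemma~\ref{L:adm} applied to $|g|$, and take $\ell$ from Lemma~\ref{L:lower}. Split the time axis into windows $\Lambda_0,\Lambda_1,\dots$, each consisting of $2\ell+1$ consecutive scales. Put $e_j:=\min_{t\in\Lambda_j}|g_t|/c_t$. By monotonicity, $|g_t|/c_t\le Ce_j$ on $\Lambda_{j-1}$. Thus the sum of $e_j$ over the windows contained in $[1,n]$ is at least $c\Sigma_n-C$.

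Let $f$ equal $e_j$ on each of these windows, $0$ on the rest of $[1,n]$, and $-\infty$ after $n$. If $g\ge0$ then $\pr(T_g>n)\le\pi(f)$. Lowering $f$ to zero one window at a time and applying Lemma~\ref{L:lower}, we get
$$
\log U_g(n)\le C-c\Sigma_n .
$$
If $g\le0$, we start from the zero barrier on $[1,n]$ and lower it by $e_j$ on each window in turn. The resulting barrier is still not below $g_t/c_t$ on $[1,n]$. Hence $\log U_g(n)\ge c\Sigma_n-C$. \qed

\section{Functional convergence}
\subsection{Proof of Theorem~\ref{T3}}
By Lemma~\ref{L:adm} and \eqref{tempered}, the variables $\sum_iR_i\phi_i(n)$ are tight under $\pr(\,\cdot\,|\,T_g>n)$. Since $A_{[\eps n]}/A_n\to\eps^d$, the bound \eqref{modulus} shows that the conditional laws of $s_n$ are tight and that every limit point is continuous. Every limit point is non-negative, because $g_n=o(c_n)$.

Fix $0<t_1<\dots<t_k\le1$ and $y_1,\dots,y_k>0$, and put $B_n:=\{s_n(t_j)>y_j,\ j\le k\}$. Imposing $B_n$ raises the barrier to a bounded level on a bounded number of scales. By Lemma~\ref{L:adm}, all the barriers involved belong to one class $\F(K)$.

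Apply Proposition~\ref{P:cross}, where $u$ indicates whether the constraints at times $t<\gamma n$ are imposed and $v$ indicates whether $B_n$ is imposed. The marginals of $Z$ have no atoms. Neither has $\inf_{[\gamma,1]}Z$ an atom at zero, by the proof of Proposition~\ref{P:rv}. Hence \eqref{IP} gives
$$
\lim_{\gamma\downarrow0}\limsup_{n\to\infty}\Big|\pr(B_n\,|\,T_g>n)-\pr\Big(Z_{t_j}>y_j,\ j\le k\,\Big|\,\inf_{[\gamma,1]}Z>0\Big)\Big|=0 .
$$
The two probabilities thus have a common limit, which does not depend on $g$. These limits determine the finite-dimensional distributions of any non-negative limit point, and the theorem follows. \qed

\subsection{Proof of Theorem~\ref{T4}}
Let $N=2^j$ and consider the constant boundary $-c_N$. The corresponding barriers are negative, so they belong to a class $\F(K)$ that does not depend on $j$. On scale $l\ge j$ their modulus is at most $C2^{-(l-j)/2}$, because $H>1/2$. By \eqref{holder}, replacing the boundary by zero from time $2^{j+h}$ onwards changes the logarithm of the survival probability by at most $C2^{-h/8}$.

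Fix $\eps>0$, choose $h$ large, and apply Proposition~\ref{P:cross} with $k=j+h$. We find $T_0$ such that, for all $j$ and all $T'\ge T\ge T_0$,
$$
\Big|\log\frac{\pr(\tau_{c_N}>NT')}{\pr(\tau_{c_N}>NT)}-\log\frac{\pr(\tau_0>NT')}{\pr(\tau_0>NT)}\Big|\le\eps .
$$
Put $\Pi(T):=\pr(\inf_{t\le T}Z_t>-1)$. By self-similarity, $\inf_{t\le T}Z_t$ has an atom at $-1$ for at most countably many $T$. For $T,T'$ outside this set we let $j\to\infty$. By \eqref{IP} and Theorem~\ref{T1},
$$
\Big|\log\frac{\Pi(T')}{\Pi(T)}-(H-1)\log\frac{T'}T\Big|\le\eps .
$$
Thus $\log(T^{1-H}\Pi(T))$ has a finite limit as $T\to\infty$ outside a countable set. Since $\Pi$ is monotone, this restriction can be dropped. \qed

\end{document}
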